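\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{question}{Question}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\ff}{\mathbb{F}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\oo}{\mathcal{O}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Spec}{\operatorname{Spec}}

\begin{document}
\title{On number fields with small squarefree discriminant}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We construct number fields of arbitrarily large degree $n$ whose discriminant is squarefree and of absolute value $n^{o(n)}$. Trinomials give about $n^n$, and the conjectured density of such fields suggests that the smallest one should have discriminant about $n^{n/2}$. The proof uses Golod--Shafarevich towers of covers of the line, the arithmetic Riemann--Roch theorem, and a geometric sieve for boxes whose sides are much shorter than the degree of the equations involved.
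\end{abstract}
\maketitle

\section{Introduction and overview of main results}
A number field with squarefree discriminant is as lightly ramified as possible at each ramified prime. Such fields exist in every degree (\cite{Uchida}, \cite{Yamamoto}, \cite{Ked}), and much is known about their number when the degree is fixed (\cite{Bha}, \cite{BSW}). K\"onig \cite{Koe} treats them as the first case of a general problem, that of minimizing the exponents in the discriminant, and produces them by specializing covers of the line.

An older problem is to minimize the size of the discriminant. By Minkowski's bound it grows at least exponentially with the degree $n$, and by Golod and Shafarevich \cite{GoSh} exponential growth occurs. The discriminants in a class field tower are, however, very high powers.

This article treats the two problems together. Trinomials yield squarefree discriminants below $2n^n$, and we know of no earlier construction giving $n^{cn}$ with $c<1$. Bhargava's conjectured count of such fields, if extrapolated to growing $n$, predicts that $c<1/2$ is impossible. We show that every $c>0$ is possible (Theorem \ref{thm:main}). As a consequence, a quadratic field can have an unramified extension with alternating group whose degree exceeds any prescribed power of the discriminant (Corollary \ref{cor:quad}).

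Our fields are generated by zeros of a random function on a curve of large genus. The curve is built from towers of covers with bounded ramification. Golod--Shafarevich towers of arithmetic surfaces were recently found by Keller and Pagano \cite{KP} and by Chenal \cite{Che}; see also \cite{Ste}. We need a variant of these towers which carries functions of bounded height, and construct it in the appendix (Section \ref{sec:app}).

The main difficulty is to make the discriminant squarefree. Ekedahl's sieve \cite{Eke} needs parameters whose range exceeds the degree, and a single such parameter would already cost a factor $n^{n}$. Theorem \ref{thm:sieve} is a replacement in which the parameters are bounded by a power of $\log n$. It deals with points over large finite fields. Over small finite fields the curves in a tower may have far too many points. We overcome this in Section \ref{sec:proof} by combining random pull-backs of pro-$\ell$ towers for several large primes $\ell$. Open questions are collected in Section \ref{sec:rel}.

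\section{Squarefree discriminants in large degree}
We write $\Delta(F)$ for the discriminant of a number field $F$, and let Galois groups act on the embeddings of $F$. The following is well known.

\begin{proposition}\label{prop:basic}
Let $F$ be a number field of degree $n\ge2$, unramified at $2$, all of whose non-trivial inertia groups are generated by a transposition. Then $\Delta(F)$ is squarefree. The Galois closure has group $S_n$, and is an $A_n$-extension of $\qq(\sqrt{\Delta(F)})$ unramified at all finite primes.
\end{proposition}
\begin{proof}
The ramification is tame, so each ramified prime occurs with exponent $1$. The inertia groups generate the Galois group, and a transitive group generated by transpositions is symmetric. Each inertia group meets $A_n$ trivially.
\end{proof}

\begin{question}
How small can a squarefree $\Delta(F)$ be in terms of $n=[F:\qq]$?
\end{question}

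\begin{remark}\label{rem:heur}
\begin{itemize}
\item[a)] The root field of $X^n-X-1$ satisfies the assumptions of Proposition \ref{prop:basic} (see \cite{Osa}) and has $|\Delta(F)|<2n^n$.
\item[b)] Let $r_2(S_n)$ be the number of elements of order at most $2$ in $S_n$. Bhargava \cite[Theorem 1.1]{Bha} proves for $n=3,4,5$, and conjectures for larger $n$, that the number of degree-$n$ fields with squarefree discriminant of absolute value below $X$ is asymptotic to
$$\frac{r_2(S_n)}{3\,n!\,\zeta(2)}\,X=n^{-n/2+o(n)}X.$$
For $c<1/2$, the sum of these quantities over all $n$, at $X=n^{cn}$, converges. One would therefore expect only finitely many such fields with $|\Delta(F)|\le n^{cn}$.
\end{itemize}
\end{remark}

Our main result shows that this expectation fails for every $c>0$. It does not affect Bhargava's conjecture for fixed $n$.

\begin{theorem}\label{thm:main}
Let $\epsilon>0$ and let $S$ be a finite set of primes. For every sufficiently large $x$ there is a number field $F$ of degree $n\in[x,(1+\epsilon)x]$ such that
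\begin{itemize}
\item[i)] $\Delta(F)$ is odd, squarefree, and not divisible by any prime in $S$;
\item[ii)] $|\Delta(F)|\le n^{\epsilon n}$.
\end{itemize}
\end{theorem}

Since $n!/2=n^{n+o(n)}$, Proposition \ref{prop:basic} gives the following. For comparison, an unramified \emph{abelian} extension of a quadratic field $K$ has degree at most $|\Delta(K)|^{1/2+o(1)}$.

\begin{corollary}\label{cor:quad}
For every $A>0$, infinitely many quadratic fields $K$ have an extension with alternating Galois group, unramified at all finite primes, of degree larger than $|\Delta(K)|^A$.
\end{corollary}

\section{Some prerequisites}
\textit{Towers of covers}. The following is proved in Section \ref{sec:app}.

\begin{proposition}\label{prop:tower}
Let $\ell$ be an odd prime. There are positive integers $d$ and $N_0$, with $\ell\mid N_0$, such that for every positive multiple $N$ of $N_0$ the following holds. There is a monic $b\in\zz[\tau]$ and, for each sufficiently large power $\mu$ of $\ell$, a Galois extension $E/\qq(\tau)$ of degree $\mu$ inside $\qq((1/\tau))$ with these properties.
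\begin{itemize}
\item[a)] Let $\mathcal A$ be the integral closure of $\zz[1/N][\tau]$ in $E$. Then $\mathcal A[1/b]$ is finite \'etale over $\zz[1/N][\tau,1/b]$. For $p\nmid N$, the ring $\mathcal A/p\mathcal A$ is the integral closure of $\ff_p[\tau]$ in an $\ff_p$-regular Galois extension $E_p/\ff_p(\tau)$ of degree $\mu$ and genus $O(\mu)$, in which $\infty$ splits completely.
\item[b)] Some small element $w$ generates $E/\qq(\tau)$, and also $E_p/\ff_p(\tau)$ for all $p\nmid N$.
\item[c)] For each $p\nmid N$, there are $\mu$ small elements reducing to a basis of $E_p/\ff_p(\tau)$.
\end{itemize}
Here $v\in E$ is called \emph{small} if it is integral over $\zz[\tau]$, all its conjugates lie in $\zz[[N/\tau]][\tau]$, and $|v|\ll\max(1,|\tau|)^d$ at all complex points with $\tau\ne\infty$. Implied constants may depend on $\ell$, on $N$, and in c) on $p$, but not on $\mu$.
\end{proposition}

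Cauchy's estimate, on a disc of radius at most $1$ avoiding the roots of $b$, gives for small $v$
\begin{equation}\label{eq:cauchy}
\left|b(\tau)^i\,d^iv/d\tau^i\right|\ll\max(1,|\tau|)^{d+i\deg b}\qquad(i=1,2).
\end{equation}

\textit{Sizes}. The \emph{size} of a polynomial over $\zz$, in any number of variables, is the maximum of its degree and the logarithm of the sum of the absolute values of its coefficients. Over $\ff_p$ it is the degree. By Gelfond's inequality, a non-zero polynomial of size $H\ge1$ has $O(H)$ irreducible factors (prime numbers included), each of size $O(H)$.

\textit{Random polynomials}. From now on $m$ is a large integer, and
$$r=\lfloor(\log m)^2\rfloor,\qquad k=r^{54},\qquad B=2r^{14},\qquad L=2^{r^{13}}.$$
Thus $k$ and $B$ are $m^{o(1)}$. The number $2^{-r}$ is \emph{negligible}, meaning $O(m^{-A})$ for every fixed $A$. A \emph{random polynomial} is $\sum_{0\le j<k}\gamma_jt^j$, with independent $\gamma_j$ uniformly distributed on $\{0,\dots,B-1\}$. An element $z$ of a field is \emph{special} if it is $0$ or a root of unity of order at most $r^{27}$. It is \emph{large} if it is not special and lies in no finite field with at most $L$ elements.

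The next lemma adapts an argument of Konyagin \cite{Kon}; compare also \cite{BV}.

\begin{lemma}\label{lem:random}
\begin{itemize}
\item[a)] Let $(a_j)$ be a non-zero sequence in a field, satisfying a linear recurrence of order at most $r$ whose characteristic roots are all large. If $I$ is an interval of at least $r^{10}$ indices, then $\sum_{j\in I}\gamma_ja_j$ takes any given value with probability at most $2^{-r}$.
\item[b)] Let $g\in\ff_p[t]$ have no special root, and let $p^{\deg g}\le L^4$. Then a random polynomial lies in any given class modulo $(p,g)$ with probability at most $2p^{-\deg g}$.
\end{itemize}
\end{lemma}
\begin{proof}
We use the following fact, valid for large $D$.

(*) If $h_1,h_2\ne0$ have degree at most $D$ and coefficients $0,\pm1$, then every common complex root of $h_1(t)$ and $h_2(t^{D^2})$ is $0$ or a root of unity of order at most $2D^2$.

Indeed, the roots of $h_2$ have absolute value below $2$. A common root is therefore an algebraic integer of degree at most $D$ and Mahler measure below $2^{1/D}$. By Dobrowolski \cite{Dob}, a non-zero algebraic integer of degree at most $D$ which is not a root of unity has measure at least $1+c(\log D)^{-3}$.

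a) Since $B$ is even, it suffices to find $r$ indices in $I$ for which the $a_j$ have distinct subset sums: then condition on everything except the parities of these $r$ coefficients. Suppose that a maximal set of such indices has fewer than $r$ elements. Every $a_j$ with $j\in I$ is a combination of the corresponding terms with coefficients $0,\pm1$.

Put $D=r^3$ and $j_0=\min I$, and let $e\in\{1,D^2\}$. For $(x_i)\in\{0,1\}^{D+1}$, the vector $(\sum_ix_ia_{j_0+ie+\nu})_{0\le\nu<r}$ takes at most $(2D+3)^{r^2}<2^{D+1}$ values. A solution of the recurrence with $r$ consecutive zeros vanishes. Hence the minimal polynomial of $(a_j)$ divides $h_1(t)$ and $h_2(t^{D^2})$ for some $h_1,h_2$ as in (*).

Let $z$ be one of its roots, and $h\in\zz[t]$ a monic irreducible factor of $h_1$ with $h(z)=0$. If $h$ divides $h_2(t^{D^2})$, then $z$ is special. Otherwise $\zz[t]/(h,h_2(t^{D^2}))$ has at most $2^{D^4+D}\le L$ elements. In both cases $z$ is not large, a contradiction.

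b) Put $D=4r^{13}\ge\deg g$. By the pigeonhole principle, there are $h_1,h_2$ as in (*) such that $g$ divides $h_1(t)$ and $h_2(t^{D^2})$ modulo $p$. Let $h$ be the monic gcd of these two polynomials over $\qq$. By (*), $th$ is invertible modulo $(p,g)$.

Let $\lambda\ne0$ be a linear form on $\ff_p[t]/(g)$, and let $a_j\in(-p/2,p/2]$ represent $\lambda(t^j)$. Suppose that $|a_j|\le p/B$ for $j_0\le j<j_0+r^{40}$. As $B>D+1$, the $\qq$-linear form $t^i\mapsto a_{j_0+i}$ kills all multiples of $h_1(t)$ and of $h_2(t^{D^2})$ of degree below $r^{40}$. It therefore kills $t^ih$ for $0\le i<D$. This forces $\lambda=0$.

So there are at least $r^{14}$ indices $j<k$ with $|a_j|>p/B$. For each of them, the mean of $\exp(2\pi i\gamma_ja_j/p)$ has absolute value at most $1/2$. All non-trivial Fourier coefficients of our distribution are thus at most $2^{-r^{14}}\le L^{-4}$.
\end{proof}

\section{A geometric sieve in short boxes: a general criterion}
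Let $Q_0,Q_1,Q_2\in\zz[t,X]$ have positive degree in $X$, and let $c\in\zz[t]$. Call $z\in\overline{\ff}_p$ a \emph{contact point} of $c$ if $z$ is large, the leading coefficients of $Q_0$ and $Q_1$ in $X$ do not vanish at $z$, and
$$Q_0(z,c(z))=Q_1(z,c'(z))=0.$$

\begin{theorem}\label{thm:sieve}
Fix $A>0$. Let $Q_0,Q_1,Q_2$ and $0\ne G\in\zz[t]$ have size at most $m^A$, and let $c$ be a random polynomial. With probability $1-o(1)$, uniformly in the $Q_i$ and $G$, none of the following occurs for any prime $p$:
\begin{itemize}
\item[i)] there are two distinct contact points $z_1,z_2\in\overline{\ff}_p$;
\item[ii)] there is a contact point $z_1\in\overline{\ff}_p$ with $Q_2(z_1,c''(z_1))=0$;
\item[iii)] there is a contact point $z_1\in\overline{\ff}_p$ with $G(z_1)=0$.
\end{itemize}
\end{theorem}

We reveal the coefficients of $c$ in blocks. Each block confines $(p,z_1,z_2)$ to a scheme of smaller dimension. The steps involve a ring $\Lambda$, a domain $\oo\supseteq\Lambda$ and an additive map $J:\zz[t]\to\oo^a$, in five cases:
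$$
\begin{array}{c|c|c|c}
 &\Lambda&\oo&J(c)\\\hline
(1)&\zz[t_1,t_2]&\Lambda&(c(t_1),c'(t_1),c(t_2),c'(t_2))\\
(2)&\zz[t_1]&\Lambda[t_2]/(P)&(c(t_1),c'(t_1),c(t_2),c'(t_2))\\
(3)&\zz[t]&\Lambda&(c,c',c'')\\
(4)&\zz&\Lambda[t]/(P)&(c,c')\\
(5)&\ff_p[t]&\Lambda&(c,c')
\end{array}
$$
Here $P$ is irreducible and involves the adjoined variable. We require the image of that variable in the fraction field of $\oo$ to be large, and in case (2) to differ from $t_1$. In all cases $a>\dim\Lambda$. A \emph{block} is a sum $\delta=\sum_{j\in I}\gamma_jt^j$ over an interval $I\subseteq[0,k)$ of at least $r^{53}$ indices.

The first lemma is a decoupling argument in the style of \cite{CTV}.

\begin{lemma}\label{lem:hyper}
Let $\Omega\supseteq\oo$ be an algebraically closed field, let $0\ne\Phi\in\Omega[X_1,\dots,X_a]$ have degree $m^{O(1)}$, and let $\delta$ be a block. Then the probability that $\Phi(J(\delta))=0$ is negligible.
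\end{lemma}
\begin{proof}
Write $\delta=\xi_0+\dots+\xi_3$, with summands supported on disjoint intervals of length at least $r^{10}$. Let $\xi,\tilde\xi$ be independent copies of one summand, and let $Z\subsetneq\Omega^a$ be irreducible of degree $m^{O(1)}$. We claim that $J(\xi-\tilde\xi)$ lies in the group $T$ of translations preserving $Z$ with negligible probability.

In characteristic $0$, $T$ is a proper subspace, so it is killed by a linear form $\lambda\ne0$. Apply Lemma \ref{lem:random}a) to $a_j=\lambda(J(t^j))$.

In case (5), $Z$ is a point or a plane curve. If $T$ is finite, then $|T|\le(\deg Z)^2$ by B\'ezout's theorem, and we use $a_j=t^j$. Otherwise $Z$ is a coset of $T$. Then $T$ is defined by a non-zero additive polynomial $\lambda=\sum_i(\alpha_iX_1^{p^i}+\beta_iX_2^{p^i})$ of degree $\deg Z$. The sequence
$$a_j=\lambda(J(t^j))=\sum_i(\alpha_i+j\beta_it^{-p^i})\,t^{jp^i}$$
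is non-zero and recurrent of order $O(\log m)$, with transcendental roots. So Lemma \ref{lem:random}a) applies again.

We now show by induction on $e$ that $J(\xi_0+\dots+\xi_e)$ lies in a given proper closed set $Z$, of dimension at most $e$ and total degree $m^{O(1)}$, with negligible probability. For $e=0$, apply Lemma \ref{lem:random}a) to the first coordinate. For $e>0$ we may take $Z$ irreducible. By Cauchy--Schwarz, the square of the probability is at most the probability that
$$J(\xi_0+\dots+\xi_{e-1})\in(Z-J(\xi_e))\cap(Z-J(\tilde\xi_e)).$$
By the claim, outside a negligible event the two translates are distinct. Their intersection then has dimension below $e$ and total degree at most $(\deg Z)^2$, so the induction hypothesis applies. The lemma is the case $e=3$.
\end{proof}

\begin{lemma}\label{lem:cut}
Let $H=m^A$ with a fixed integer $A\ge1$, and let $R_1,\dots,R_a\in\oo[X]$ be non-constant. Assume that $P$ and suitable lifts of the $R_i$ have size at most $H$, and in case (5) that $\log p\le H$. Let $\delta$ be a block, and let $\eta$ be an independent polynomial of degree below $k$ with coefficients in $\{0,\dots,B-1\}$, distributed in any way. Then there is a non-zero $g\in\Lambda$ of size $H^{O(1)}$, depending on $\delta$ but not on $\eta$, such that with probability at least $1-2/H$
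$$g\in I(\delta+\eta):=\bigl(R_1(J_1(\delta+\eta)),\dots,R_a(J_a(\delta+\eta))\bigr)\subseteq\oo.$$
\end{lemma}
\begin{proof}
Let $D$ be a fixed large power of $H$. The exponents $O(1)$ below do not depend on this power. Take $K=D^a/H^2$ copies $\eta_1,\dots,\eta_K$ of $\eta$, independent of each other and of $\delta$.

We first find $0\ne\Phi\in\Lambda[X_1,\dots,X_a]$, of degree below $D$ in each variable, which vanishes at all $J(\eta_i)\in\oo^a$. In cases (2) and (4), multiply each condition by a power of the leading coefficient of $P$ and divide by $P$ with remainder. In all cases we obtain at most $KH=D^a/H$ linear equations over $\Lambda$ in $D^a$ unknowns, with coefficients of size at most $X=DH^{O(1)}$.

The logarithm of the number of elements of $\Lambda$ of size at most $X$ has order of magnitude $X^{\dim\Lambda}$, times $\log p$ in case (5). On vectors with entries of size at most $X$, our linear forms take values of size at most $3X$. The pigeonhole principle therefore gives a solution $\Phi\ne0$ of size $DH^{O(1)}$, chosen independently of $\delta$.

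Put $\widetilde\Phi=\Phi((X_1,\dots,X_a)-J(\delta))$. Eliminate $X_1,\dots,X_a$ by taking successive resultants with $R_1(X_1),\dots,R_a(X_a)$. In cases (2) and (4), take one more resultant with $P$. This gives $g\in\Lambda$ of size $DH^{O(1)}$ in the ideal $(\widetilde\Phi,R_1(X_1),\dots,R_a(X_a))$ of $\oo[X_1,\dots,X_a]$. Evaluating at $J(\delta+\eta_i)$ shows that $g\in I(\delta+\eta_i)$ for all $i$. Moreover $g=0$ only if $\Phi(\theta-J(\delta))=0$ for one of the at most $H^a$ tuples $\theta$ of roots of the $R_i$. By Lemma \ref{lem:hyper} this has probability at most $1/(2H)$.

Let $\mathcal G$ be the set of all non-zero elements of $\Lambda$ satisfying the size bound for $g$. Since $\dim\Lambda\le a-1$, we have $\log|\mathcal G|\le D^{a-1}H^{O(1)}$. For fixed $\delta$ and $g\in\mathcal G$, let $\pi(\delta,g)$ be the probability that $g\in I(\delta+\eta)$. By Markov's inequality and the union bound,
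$$\sum_{g\in\mathcal G}\pi(\delta,g)^K\ge\frac12$$
for all $\delta$ outside an event of probability at most $1/H$. For such $\delta$, some $g$ satisfies
$$\pi(\delta,g)\ge1-\frac{\log(2|\mathcal G|)}{K}\ge1-\frac{H^{O(1)}}{D}\ge1-\frac1H.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sieve}]
Write $c=\delta_1+\dots+\delta_5$ as a sum of five blocks. In step $\nu\le4$ we fix the earlier blocks and apply Lemma \ref{lem:cut} with $\delta=\delta_\nu$ and $\eta=\delta_{\nu+1}+\dots+\delta_5$. The $R_i$ are the relevant $Q_i$, with $X$ shifted by the contribution of the earlier blocks. Each step uses the lemma $m^{O(1)}$ times. We take $H$ larger than $m$ times this number, so the step fails with probability $O(1/m)$.

We skip every $P$ which violates the requirements following the table, and every $P$ or $p$ which kills a leading coefficient of $Q_0$ or $Q_1$. These cannot arise from i)--iii). Outside the failure events, any occurrence of i), ii) or iii) is now confined as follows.

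\emph{Step 1.} By case (1), in i) we have $P(z_1,z_2)=0$ for one of $m^{O(1)}$ irreducible $P\in\zz[t_1,t_2]$ of size $m^{O(1)}$.

\emph{Step 2.} Apply case (2) to each $P$ involving $t_2$, and case (3) to $Q_0,Q_1,Q_2$. Multiply the resulting polynomials together, and by $G$ and the $P$ not involving $t_2$. This gives $0\ne G_2\in\zz[t]$ of size $m^{O(1)}$ with $G_2(z_1)=0$ in each of i)--iii).

\emph{Step 3.} Apply case (4) to the non-constant irreducible factors of $G_2$. The product of the resulting integers and the content of $G_2$ is a non-zero integer of size $m^{O(1)}$, and it is divisible by $p$.

\emph{Step 4.} Apply case (5) to each prime factor of this integer. This places $(p,z_1)$ in a list of $m^{O(1)}$ pairs which does not depend on $\delta_5$.

\emph{Step 5.} For a given pair in the list, Lemma \ref{lem:random}a) shows that $z_1$ is a contact point with probability at most $m^A2^{-r}$. Summing over the list finishes the proof.
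\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}
Fix an integer $s\ge\max(2,74/\epsilon)$ and distinct primes $\ell_1,\dots,\ell_s>s+2$. Fix an even $N$ divisible by the primes in $S$ and by the numbers $N_0$ attached to the $\ell_j$. Fix distinct primes $p_1,\dots,p_s\nmid N$ and put $N_1=Np_1\cdots p_s$. Implied constants may depend on these choices.

Given $x$, put $m=\lfloor x^{1/(s+16)}\rfloor$, and let $m_j$ be the power of $\ell_j$ in $[m,\ell_jm)$. Set
$$M=m_1\cdots m_s\asymp m^s,\qquad\kappa=\lceil x/M\rceil\asymp m^{16},\qquad n=\kappa M.$$
Then $x\le n\le(1+\epsilon)x$ for large $x$. Proposition \ref{prop:tower}, for $\ell_j$ and $\mu=m_j$, provides $b_j$, $E_j$, $\mathcal A_j$, $w_j$, and small elements $v_{j1},\dots,v_{jm_j}$ forming a basis modulo $p_j$.

There is a monic $\Psi\in\zz[t]$ of degree at most $m^{11}$, with coefficients $0,\pm1$, which vanishes at all special elements and on all finite fields with at most $m^5$ elements. Indeed, consider the $2^{m^{11}}$ polynomials of degree below $m^{11}$ with coefficients $0,1$. Their values on these fields and their residues modulo $t^i-1$, for $i\le r^{27}$, form only $\exp(O(m^{10}\log m))$ patterns. Take $\pm t$ times the difference of two polynomials with the same pattern.

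Let $c$, $c_j$ and $c_{ji}$, for $1\le j\le s$ and $1\le i\le s+2$, be independent random polynomials. Put
$$\varphi_j=t^k+N_1c_j,\qquad\beta=\prod_jb_j(\varphi_j),\qquad e=\kappa-\deg(\Psi\beta).$$
Pull back $\Spec\mathcal A_j[1/b_j]$ along $\tau=\varphi_j(t)$, and let $Y$ be the fibre product of these $s$ covers over $\Spec\zz[1/N][t,1/\beta]$. It is finite \'etale of degree $M$, so $d/dt$ extends to $Y$. Substituting $\varphi_j$ into the conjugates of elements of $E_j$ gives $M$ expansions in $\qq((1/t))$ of each function on $Y$. We call these its \emph{sheets}. The sheets of $w_j$ and $v_{ji}$ lie in $\zz((1/t))$. We study the zeros on $Y$ of
\begin{equation}\label{eq:f}
f=1+\Psi\beta\,\bigl(h+N_1(u+c)\bigr),
\end{equation}
where
$$u=\sum_{j=1}^s\sum_{i=1}^{s+2}c_{ji}w_j^i,\qquad h=t^e+a_0+\sum_{j=1}^s\sum_{i=1}^{m_j}a_{ji}v_{ji}.$$
The polynomials $a_0,a_{ji}\in\zz[t]$ are chosen in the next lemma. They are not random, since $\varphi_j$ and $\beta$ are fixed modulo $N_1$.

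\begin{lemma}\label{lem:local}
There are $a_0,a_{ji}$ with coefficients in $[0,N_1)$, $\deg a_0<e$ and $\deg a_{ji}\le e-m^2$, such that:
\begin{itemize}
\item[i)] for $p\mid N$, all $a_{ji}$ vanish modulo $p$, and $f_0=1+\Psi\beta(t^e+a_0)$ is squarefree modulo $p$;
\item[ii)] the zeros of $f$ on $Y\otimes\ff_{p_j}$ are simple, with residue degrees divisible by $m_j\kappa$.
\end{itemize}
\end{lemma}
\begin{proof}
By the Chinese remainder theorem we may treat one prime at a time.

For $p\mid N$, choose $a_0$ uniformly modulo $p$. For a monic irreducible $\pi$, the probability that $\pi^2\mid f_0$ is at most $p^{-2\deg\pi}+p^{-e}$. The sum over $\deg\pi\le\kappa/2$ is at most $-\log(1-1/p)+2p^{\kappa/2-e}<1$.

For $p=p_j$, let $a_{j'i}\equiv0$ for $j'\ne j$. Let $C$ be the curve obtained by reducing $E_j$ modulo $p$ and pulling back along $\tau=t^k$. Since $\infty$ is split in one cover and totally ramified in the other, $C$ is geometrically irreducible of degree $m_j$ over the $t$-line. This cover is tame, so $C$ has genus $O(mk)$. Write $\infty_C$ for the polar divisor of $t$. The discriminant $\theta\in\ff_p[t]$ of the basis $(v_{ji})_i$ has degree $O(mk)$.

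Choose $a_0$ of degree below $\deg\theta$ with $\theta\mid t^e+a_0$. Then $f_1=1+\Psi\beta(t^e+a_0)$ is $1$ modulo $\Psi\beta\theta$. Let $\mathfrak m$ be the sum of $m^3\infty_C$ and the zero divisor of $\Psi\beta\theta$, so that $\deg\mathfrak m\ll m^{12}$. There are $p^{O(m^{12})}$ ray classes modulo $\mathfrak m$ of each degree, and the zero divisor of $f_1$ has degree $m_j\kappa\gg m^{17}$. By Weil's Riemann hypothesis for ray class $L$-functions, its class contains a prime divisor $\mathfrak P$.

Thus there is a function $f_2$ with divisor $\mathfrak P-\kappa\infty_C$ and $f_2/f_1\equiv1$ modulo $\mathfrak m$. The function $(f_2-f_1)/(\Psi\beta)$ is divisible by $\theta$ and has poles of order at most $e-m^3$. By Cramer's rule it equals $\sum_ia_{ji}v_{ji}$, with polynomials $a_{ji}$ of degree at most $e-m^3+O(mk)$. With this choice, $f$ is modulo $p$ the pull-back of $f_2$ under an \'etale map.
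\end{proof}

Call a prime $p\nmid N_1$ \emph{bad} if $f$ has two distinct multiple zeros, or a zero of order at least $3$, in $Y(\overline{\ff}_p)$.

\begin{lemma}\label{lem:field}
The zeros of $f$ in $Y(\overline{\qq})$ are simple and form one Galois orbit of length $n$. If no prime is bad, the corresponding field $F$ has squarefree discriminant prime to $N_1$, and $|\Delta(F)|\le m^{74n}$.
\end{lemma}
\begin{proof}
The function $f$ is integral over $\zz[t]$, and each sheet has leading term $t^\kappa$. So its norm $R\in\zz[t]$ is monic of degree $n$. At a zero of $f$, the value of $t$ is an algebraic integer, and $\Psi\beta$ is a unit by \eqref{eq:f}. Hence $f$ has $n$ zeros in $Y(\overline{\qq})$, counted with multiplicity, and they are integral points of $Y$ away from $N$.

Let $p\mid N$, let $W$ be the ring of Witt vectors of $\overline{\ff}_p$, and let $t_0\in W$ lift one of the $\kappa$ roots of $f_0$ modulo $p$. Then $t_0$ is a unit, because $\Psi(0)=0$. So $\beta$ and the $\varphi_j$ are units in $W[[t-t_0]]$, and power series in $N/\varphi_j$ converge in this ring. Therefore $Y$ splits into $M$ disjoint sections over $W[[t-t_0]][1/p]$. On each of them $f$ lies in $W[[t-t_0]]$ and is congruent to $f_0$ modulo $p$. Hensel's lemma gives $\kappa M=n$ distinct zeros over $W[1/p]$. Thus all zeros are simple, inertia at $p$ fixes them, and $f'$ is $p$-integral at each of them.

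For $p\nmid N$, the completed local ring of $Y\otimes W$ at $\bar y\in Y(\overline{\ff}_p)$ has the form $W[[t-t_0]]$. By Weierstrass preparation, the number of zeros reducing to $\bar y$ is the order of $f$ at $\bar y$ modulo $p$. Inertia permutes these zeros among themselves. For $p=p_j$, Lemma \ref{lem:local} now shows that inertia acts trivially and that every Galois orbit has length divisible by $m_j\kappa$. The $m_j$ are pairwise coprime, so there is only one orbit.

If $p\nmid N_1$ is not bad, inertia at $p$ is trivial or generated by a transposition. In the latter case $p$ divides the norm of the non-zero algebraic integer $f'(y)$, where $y$ is a zero of $f$. So if no prime is bad, $\Delta(F)$ is squarefree by Proposition \ref{prop:basic}, and it divides this norm.

At a complex point put $T=\max(1,|t|)$. We have
$$|\Psi\beta|\le m^{11+o(1)}T^{\kappa-e},\qquad|h+N_1(u+c)|\le m^{17+o(1)}T^e.$$
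Hence $|f|\le m^{29}T^\kappa$. Differentiating a polynomial factor costs at most $\kappa\ll m^{16}$. By \eqref{eq:cauchy}, $|\beta w_j'|$ and $|\beta v_{ji}'|$ are at most $m^{o(1)}T^{O(k)}$, and this power of $T$ is absorbed because $a_{ji}$ and $c_{ji}$ have degree at most $e-m^2$. So $|f'|\le m^{45}T^\kappa$.

The product of $T$ over the zeros of $f$ is the Mahler measure of $R$, which is at most $m^{29M}$. The norm of $f'(y)$ therefore has absolute value at most $m^{45n}m^{29M\kappa}=m^{74n}$.
\end{proof}

It remains to exclude bad primes. As in \cite{Poo}, we distinguish points by the size of their residue field. Note that $\Psi\beta$ is non-zero at every zero of $f$ modulo $p$.

\begin{lemma}\label{lem:small}
With probability $1-o(1)$, the following hold for all $p\nmid N_1$.
\begin{itemize}
\item[i)] No multiple zero $y\in Y(\overline{\ff}_p)$ has $p<|\ff_p(t(y))|\le L$.
\item[ii)] If $p\le L$, there is at most one multiple zero $y$ with $t(y)\in\ff_p$, and its order is $2$.
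\end{itemize}
\end{lemma}
\begin{proof}
We take a union bound over values $z=t(y)$ with $\Psi(z)\ne0$ and $q=|\ff_p(z)|\le L$. Such a $z$ is not special, and $q>m^5$. Each event below depends only on the classes of our $O(1)$ random polynomials modulo $\pi^3$ or $\pi^2\tilde\pi^2$, where $\pi,\tilde\pi$ are minimal polynomials of such values. By Lemma \ref{lem:random}b) we may treat these classes as uniformly distributed, at the cost of a constant factor.

Say that a point $y$ above $z$ is \emph{of the first kind} if all $w_j(y)$ lie in $\ff_q$. If $w_j(y)\notin\ff_q$, its degree over $\ff_q$ is a power of $\ell_j$, so it exceeds $s+2$. Varying the $c_{ji}(z)$, we see that $f(y)=0$ has probability at most $q^{-s-2}$. Zeros not of the first kind therefore occur with total probability
$$\ll\sum_{q>m^5}q\cdot Mq^{-s-2}=o(1).$$
We disregard them from now on.

Let $P_j(\tau,X)$ be the minimal polynomial of $w_j$. Its discriminant is non-zero modulo $p$ and has $O(m^2)$ roots. For any other $\tau_0\in\ff_q$, a root of $P_j(\tau_0,X)$ in $\ff_q$ forces the fibre to split completely, because the cover is Galois. By Weil's bound there are at most $2q/m_j$ such fibres. So $P_j(\varphi_j(z),X)$ has a root in $\ff_q$ with probability at most $3/m_j$, independently for each $j$. Consequently, points of the first kind above $z$ exist with probability $O(1/M)$, and their expected number is $O(1)$.

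Varying $c$, a given point is a multiple zero with probability at most $q^{-2}$. Thus i) fails with probability $O(\sum1/q)=o(1)$, the sum being over proper prime powers $q>m^5$.

Now let $q=p$. A zero of order at least $3$ above $z$ has probability $O(p^{-3})$. Multiple zeros above two given distinct values have probability $O(p^{-4})$. Both cases contribute $O(\sum_{p>m^5}p^{-2})$ in total.

Finally, consider distinct multiple zeros $y,\tilde y$ above the same $z\in\ff_p$. If $w_j(y)=w_j(\tilde y)$ for all $j$, then some $\varphi_j(z)$ is a root of the discriminant of $P_j$. This case has probability
$$\ll\frac{m^2}{p}\cdot\frac mM\cdot\frac M{p^2},$$
and the sum over $z$ and $p>m^5$ is $O(m^{-2})$. If instead $w_j(y)\ne w_j(\tilde y)$ for some $j$, the four vanishing conditions determine $c$ and $c_{j1}$ modulo $(t-z)^2$. By Chebyshev's bound, this case contributes
$$\ll\sum_p\frac pM\min\left(1,\frac{M^2}{p^4}\right)\ll\frac1{\log M}.\qedhere$$
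\end{proof}

\begin{lemma}\label{lem:large}
With probability $1-o(1)$, for every $p\nmid N_1$ there is at most one multiple zero $y\in Y(\overline{\ff}_p)$ with $t(y)$ large, and its order is $2$.
\end{lemma}
\begin{proof}
Write $f=N_1\Psi\beta(c-\omega)$, where $\omega=-u-(h+1/(\Psi\beta))/N_1$ does not depend on $c$. Two distinct sheets differ in some $w_j$, so $\omega$ agrees on them for at most one value of $c_{j1}$. Hence the $M$ sheets of $\omega$ are distinct with probability at least $1-M^2B^{-k}$. Fix all random polynomials other than $c$ so that this holds. For $i=0,1,2$ put
$$Q_i(t,X)=\prod_{\text{sheets}}N_1(\Psi\beta)^3\bigl(X-\omega^{(i)}\bigr).$$
The coefficients are rational functions of $t$ lying in $\zz((1/t))$. By \eqref{eq:cauchy}, the function $N_1(\Psi\beta)^3\omega^{(i)}$ is bounded by $m^{O(1)}\max(1,|t|)^{m^{O(1)}}$. So $Q_i$ lies in $\zz[t,X]$ and has size $m^{O(1)}$. The discriminant $G$ of $Q_0$ with respect to $X$ is non-zero and also has size $m^{O(1)}$.

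A multiple zero with $z=t(y)$ large makes $z$ a contact point. If its order exceeds $2$, then $Q_2(z,c''(z))=0$. If there are two zeros above $z$, then $c(z)$ is a multiple root of $Q_0(z,X)$, so $G(z)=0$. The lemma now follows from Theorem \ref{thm:sieve}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Choose the random polynomials so that the conclusions of Lemmas \ref{lem:small} and \ref{lem:large} hold, and let $p\nmid N_1$. Suppose that a multiple zero $y$ has $t(y)\notin\ff_p$. Then $t(y)$ is large by Lemma \ref{lem:small}i), so $y$ and its Frobenius conjugate contradict Lemma \ref{lem:large}.

Thus all multiple zeros have $t(y)\in\ff_p$. It follows that $p$ is not bad, by Lemma \ref{lem:small}ii) if $p\le L$ and by Lemma \ref{lem:large} if $p>L$. Lemma \ref{lem:field} gives the required field, since $m^{74n}\le n^{74n/s}\le n^{\epsilon n}$.
\end{proof}

\section{Some related problems}\label{sec:rel}
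\subsection{Bounded root discriminant}
Theorem \ref{thm:main} does not reach the exponential order of Minkowski's bound. Our root discriminant is bounded by a power of $m$, mainly because $\Psi$ has to remove all points over fields with at most $m^5$ elements. We leave open whether fields with squarefree discriminant can have bounded root discriminant. We also do not obtain every large degree, since our proof of irreducibility uses that $M$ divides $n$.

\subsection{Cubefree discriminants}
K\"onig \cite{Koe} shows that $A_n$-fields with cubefree discriminant exist for all $n\ge3$. It is natural to ask whether their discriminants can also be $n^{o(n)}$. His argument rests on Mestre's pencils with $3$-cycle inertia. Our method would need an analogue of these pencils on curves of large genus.

\section{Appendix: Construction of the towers}\label{sec:app}
We prove Proposition \ref{prop:tower}. As in \cite{KP}, \cite{Che} and \cite{Ste}, the towers come from fundamental groups of arithmetic surfaces. Placing the branch points in $\ell$-adically close pairs is familiar from Mumford curves and Harbater's patching. Cutting a tower by relations of high depth is as in \cite{HMR}.

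We use the Golod--Shafarevich criterion in the following form (see \cite{Ers}). A pro-$\ell$ group with $\nu$ generators and relations of Zassenhaus depths $d_i$ is infinite if $1-\nu y+\sum y^{d_i}<0$ for some $y\in(0,1)$.

\begin{lemma}\label{lem:gs}
There are an infinite Galois pro-$\ell$ extension $E_\infty/\qq(\tau)$ inside $\qq((1/\tau))$, a finite Galois subextension $E^*$ with a regular projective model $\mathcal Y\to\pp^1_\zz$, a finite set $T\ni\ell$ of primes, and a monic $b_0\in\zz[\tau]$ such that:
\begin{itemize}
\item[i)] over $\zz[1/T]$, the scheme $\mathcal Y$ is smooth, finite over $\pp^1$, and \'etale over the complement of $b_0=0$;
\item[ii)] the normalization of $\mathcal Y$ in any finite subextension of $E_\infty/E^*$ is \'etale over $\mathcal Y$.
\end{itemize}
\end{lemma}
\begin{proof}
\emph{An abelian cover.} Let $K=\qq(\zeta_\ell)$ and $U=\Gal(K/\qq)$, with cyclotomic character $\chi$. For large $a$, let $\Sigma$ be the set of elements $\sum_{i=1}^{\ell-1}x_i\zeta_\ell^i$, with integers $0\le x_i<\ell^a$, which have trivial stabilizer in $U$. Let $\alpha_1,\dots,\alpha_h$ represent the $U$-orbits, so that $h\asymp\ell^{a(\ell-1)}$. Put
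$$f_\alpha=1+\frac{\ell^{a+3}}{\tau-\alpha},\qquad b_0=\prod_{\alpha\in\Sigma}(\tau-\alpha)(\tau-\alpha+\ell^{a+3}).$$
The roots of $b_0$ are distinct, and their differences have norm $O(h)$. Let $T$ consist of $\ell$ and the primes dividing these norms. Then $|T|\ll h/\log h$.

Let $g_i=\prod_{\sigma\in U}f_{\sigma\alpha_i}^{e_\sigma}$, where $e_\sigma\chi(\sigma)\equiv1$ modulo $\ell$. By Kummer theory, $K(\tau,g_1^{1/\ell},\dots,g_h^{1/\ell})$ is abelian over $\qq(\tau)$ with group $(\zz/\ell)^h\times U$. Let $F_1/\qq(\tau)$ be its $\ell$-part, and let $F_0\subset F_1$ be the degree-$\ell$ extension corresponding to $g_1\cdots g_h$. The place $\infty$ splits completely in $F_1$. The curve $X_0$ of $F_0$ has genus $g\ll h$. It is ramified over every root of $b_0$, so $F_1/F_0$ is unramified on $X_0$.

\emph{A model at $\ell$.} Let $\mathcal P$ be the normalized closure, over $\zz[\zeta_\ell]$, of the image of the line under $(\tau,(\ell^a/(\tau-\alpha))_{\alpha\in\Sigma})$ in a product of projective lines. Let $\mathcal X_0$ be the normalization of $\mathcal P/U$ in $F_0$. Away from $\ell$ we have $\mathcal P=\pp^1$, so $\mathcal X_0$ has the properties listed in i).

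Consider a point of $\mathcal P$ of characteristic $\ell$. At most one of the functions $\ell^a/(\tau-\alpha)$ fails to be regular there, since otherwise $(\alpha-\alpha')/\ell^a$ would be integral for some $\alpha\ne\alpha'$. All the other $f_\alpha$ are $1$ modulo $\ell^3$, and hence are $\ell$-th powers in the henselization. So the inertia group of the point in $\Gal(KF_1/K(\tau))$ injects into $\Gal(KF_0/K(\tau))$. As $|U|$ is prime to $\ell$, it follows that $F_1/F_0$ is \'etale over $\mathcal X_0\otimes\zz_{(\ell)}$.

\emph{Counting relations.} Let $F_\infty$ be the maximal pro-$\ell$ extension of $F_0$ which is \'etale over $\mathcal X_0\otimes\zz_{(\ell)}$ and split at all $\ell$ points above $\infty$. It is Galois over $\qq(\tau)$ and contains $F_1$. Hence $\Gamma=\Gal(F_\infty/F_0)$ needs $\nu\ge h-1$ generators.

Let $\Pi$ be the geometric pro-$\ell$ fundamental group of $X_0$, based at a point above $\infty$. It has $2g$ generators and one relation. The base point splits the arithmetic fundamental group, so the Galois $\ell$-covers over $\qq$ in which it splits correspond to quotients of the coinvariants of $\Pi$ under $G_\qq$.

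For a prime $p$, let $\Pi_p$ be the pro-$\ell$ fundamental group of $\mathcal X_0$ over the strict henselization of $\zz_{(p)}$. Since $\mathcal X_0$ is normal and the base point extends to a section, $\Pi\to\Pi_p$ is onto. A cover split at the base point is \'etale over $p$ exactly if it kills the kernel. For $p\notin T$ this kernel is trivial, and inertia at $p$ acts trivially on $\Pi$, by Grothendieck's specialization theorem \cite[X]{SGA}. Thus $\Gamma$ arises from $\Pi$ by three kinds of relations.
\begin{itemize}
\item[(1)] \emph{Coinvariants.} The group $\Pi$ is an equivariant subquotient of the pro-$\ell$ fundamental group of the line minus the roots of $b_0$. On the Frattini quotient of the latter, $G_K$ acts trivially. So $G_K$ acts on $\Pi$ through a pro-$\ell$ group unramified outside $T$. By class field theory, the image of $G_\qq$ therefore has $O(|T|)$ generators $\sigma$. It suffices to impose $\sigma(\gamma)=\gamma$ for these $\sigma$ and the $2g$ generators $\gamma$.
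\item[(2)] \emph{The kernel of $\Pi\to\Pi_\ell$.} By properness, $\Pi_\ell$ is the pro-$\ell$ fundamental group of the geometric special fibre. This is a proper curve in characteristic $\ell$, so its $H^2$ with coefficients $\zz/\ell$ vanishes. Hence $\Pi_\ell$ is free and the surjection splits. Its kernel is then normally generated by $2g$ elements.
\item[(3)] \emph{The other points above $\infty$.} Their decomposition groups in the coinvariants are pro-$\ell$ quotients of $G_\qq$ unramified outside $T$. Each has $O(|T|)$ generators.
\end{itemize}
So a minimal presentation of $\Gamma$ has $R\ll h^2/\log h$ relations. Fix $a$ so large that $1-\nu y+Ry^2<0$ at $y=2/\nu<1$.

\emph{The remaining primes.} By resolution of singularities \cite{Lip}, there is a regular projective model $\mathcal X_0'\to\mathcal X_0$, an isomorphism outside $T$, whose reduced fibres have strict normal crossings. Each of the finitely many components above $T\setminus\{\ell\}$ has procyclic inertia in $\Gamma$. Impose the relations $\gamma^{\ell^e}=1$ for generators $\gamma$ of these inertia groups, and for their conjugates under coset representatives of $\Gamma$ in $\Gal(F_\infty/\qq(\tau))$. These relations have depth at least $\ell^e$. For large $e$ the quotient is therefore still infinite, and we let $E_\infty$ be the corresponding field.

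By Abhyankar's lemma \cite[XIII.5]{SGA}, the inertia group at a point of $\mathcal X_0'$ is abelian and generated by the inertia groups of the components through it. So these groups are now finite, and they fall into finitely many conjugacy classes. Choose a finite Galois $E^*/\qq(\tau)$ containing $F_0$ such that $\Gal(E_\infty/E^*)$ meets all of them trivially. Then $E_\infty/E^*$ is \'etale over the normalization of $\mathcal X_0'$ in $E^*$. Take for $\mathcal Y$ a desingularization of this normalization, unchanged outside $T$.
\end{proof}

Let $E/\qq(\tau)$ be Galois of finite degree $\mu$, with $E^*\subseteq E\subset E_\infty$. Every large power of $\ell$ occurs as $\mu$, and $E$ has genus $O(\mu)$. Let $\pi:\mathcal X\to\mathcal Y$ be the corresponding \'etale cover. Let $V$ be the lattice of elements of $E$ which are integral over $\zz[\tau]$ and have poles of order at most $d$. For $v\in V\otimes\mathbb R$, let $\|v\|$ be the maximum of $|v|$ over $|\tau|=1$.

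By the maximum principle, $|v|\le\|v\|\max(1,|\tau|)^d$ everywhere. A non-zero $v\in V$ has $\|v\|\ge1$, since its norm to $\zz[\tau]$ is non-zero.

\begin{lemma}\label{lem:rr}
There are $d$ and $C$, independent of $E$, such that $V$ has rank $\rho\ge0.9(d+1)\mu$ and, for every $X>0$, contains at least $(X/C)^\rho$ elements with $\|v\|\le X$.
\end{lemma}
\begin{proof}
We have $V=H^0(\mathcal X,\pi^*\mathcal L)$ with $\mathcal L=\tau^*\oo(d)$. For large $d$, the bound on $\rho$ follows from Riemann--Roch. Fix a K\"ahler metric on $\mathcal Y(\cc)$ and a metric of positive curvature on $\tau^*\oo(1)$, both invariant under complex conjugation, and pull them back to $\mathcal X$. Take $d$ so large that the product of $\mathcal L$ with the tangent bundle has positive curvature. By the Bochner--Kodaira inequality, the Laplacian on $(0,1)$-forms with values in $\pi^*\mathcal L$ is then bounded below by some $\lambda>0$ independent of $E$. In particular, $H^1(\mathcal X,\pi^*\mathcal L)$ is finite.

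By the arithmetic Riemann--Roch theorem \cite{GiSo}, the arithmetic degree of the determinant of cohomology of a hermitian bundle $\mathcal E$ on $\mathcal Y$, with its Quillen metric, is a linear function of the arithmetic Chern character $\widehat{\mathrm{ch}}(\mathcal E)$. The pull-back of $\pi_*\oo_{\mathcal X}$ to $\mathcal X$ is isometrically trivial. The projection formula therefore gives $\widehat{\mathrm{ch}}(\pi_*\oo_{\mathcal X})=\deg\pi$. So the degree for $\mathcal L\otimes\pi_*\oo_{\mathcal X}$ is $\deg\pi$ times the degree for $\mathcal L$, and is $O(\mu)$.

The analytic torsion is also $O(\mu)$. To see this, let $\Theta_{\mathcal X}$ and $\Theta_{\mathcal Y}$ be the heat traces of the above Laplacians. The derivative at $0$ of the spectral zeta function on $\mathcal X$ differs from $\deg\pi$ times that on $\mathcal Y$ by
$$\int_0^\infty\bigl(\Theta_{\mathcal X}(y)-\deg\pi\cdot\Theta_{\mathcal Y}(y)\bigr)\frac{dy}y.$$
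Write both heat kernels as sums over deck transformations of the common universal cover. The identity terms cancel, and the Gaussian bound for the others shows that the bracket is $O(\mu e^{-c/y})$ for $y\le1$. For $y\ge1$ it is $O(\mu e^{-\lambda y})$, by the spectral gap.

It follows that $\log\operatorname{covol}(V)+\log|H^1(\mathcal X,\pi^*\mathcal L)|=O(\mu)$ for the $L^2$-metric. Hence $\operatorname{covol}(V)\le e^{O(\mu)}$.

It remains to compare the two norms. The cover splits over a fixed disc around $\infty$. Write $v=\tau^d\sum_{j\ge0}a_{ij}\tau^{-j}$ on the $i$-th sheet. Cauchy's estimates give $|a_{ij}|\le C_1^{j+1}\|v\|_{L^2}$, with $C_1\ge1$ independent of $E$. On the set defined by $|a_{ij}|\le(2C_1)^{j+1}$ for all $i,j$, the maximum principle gives $\|v\|\ll1$.

By \v Sid\'ak's inequality \cite{Sid}, the standard Gaussian measure of an intersection of symmetric slabs is at least the product of their measures. Our slabs have half-width at least $2^{j+1}$, and there are $\mu$ of them for each $j$. So the set has Gaussian measure, and hence volume, at least $e^{-O(\mu)}$. The lemma follows from van der Corput's form of Minkowski's theorem.
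\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:tower}]
For primes outside $T$, part a) follows from Lemma \ref{lem:gs}, since a smooth proper curve with geometrically connected generic fibre has geometrically connected fibres.

Every proper intermediate field of $E/\qq(\tau)$ lies in one of at most $\mu$ subfields of index $\ell$. Each of these meets $V$ in rank at most $d\mu/\ell+1\le\rho/2$. So it contains at most $(1+2X)^{\rho/2}$ elements of $V$ with $\|v\|\le X$. For a large constant $X$, Lemma \ref{lem:rr} therefore gives a generator $w\in V$ with $\|w\|\le X$. Suppose that an automorphism $\sigma\ne1$ fixes $w$ modulo some $p\notin T$. Then $p^\mu$ divides the norm of $\sigma w-w$, and so $p\le2X$. This gives the generator in b).

Now let $p\notin T$ be large. Each class of $V/pV$ contains at most $3^\rho$ elements with $\|v\|\le p$. By Lemma \ref{lem:rr}, these elements therefore span a subspace of $V/pV\subset E_p$ of dimension at least $0.9\rho>(d+1)\mu/2$. Let $\mu'$ be the dimension of their span over $\ff_p(\tau)$.

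Expand at the $\mu$ places above $\infty$. The vectors of leading coefficients span a space of dimension at most $\mu'$, and the possible pole orders are $0,\dots,d$. Hence $0.9\rho\le(d+1)\mu'$, so $\mu'>\mu/2$. A subspace of this dimension is not totally isotropic for any form $\operatorname{Tr}(zvv')$ with $z\ne0$. So the products $vv'$ with $\|v\|,\|v'\|\le p$ span $E_p$. This gives the basis in c).

Next consider the expansions at $\infty$. Each embedding $E^*\to\qq((1/\tau))$ over $\qq(\tau)$ gives a formal point of $\mathcal Y$. Choose an affine chart around its specialization at $p$. By Eisenstein's theorem on algebraic power series, the point is defined over $\zz_p[[z]]$, where $z=1/(p^{e_p}\tau)$ for some $e_p$ independent of $E$. For $p\notin T$ we may take $e_p=0$, by Lemma \ref{lem:gs}i).

The pull-back of $\pi$ to $\zz_p[[z]]$ is finite \'etale and split along $z=0$, so it is split. Thus all conjugates of elements of $V$ lie in $\tau^d\zz_p[[z]]$.

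Let $N_0$ be divisible by all primes in $T$, by all $p^{e_p}$, and by the finitely many primes excluded in the proofs of b) and c). Given a multiple $N$ of $N_0$, take $N^2\tau$ as the new coordinate. Multiply the elements of $V$ by $N^{2d}$, and let $b$ be the monic polynomial whose roots are $N^2$ times those of $b_0$. Then $w$ and the products $vv'$ become small, with $2d$ in place of $d$. Nothing changes at the primes not dividing $N$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Bha} M. Bhargava, \emph{The geometric sieve and the density of squarefree values of invariant polynomials}, arXiv:1402.0031.
\bibitem{BSW} M. Bhargava, A. Shankar, X. Wang, \emph{Squarefree values of polynomial discriminants I}, Invent. Math. 228 (2022).
\bibitem{BV} E. Breuillard, P. Varj\'u, \emph{Irreducibility of random polynomials of large degree}, Acta Math. 223 (2019).
\bibitem{Che} P. Chenal, \emph{A proper arithmetic surface with infinite \'etale fundamental group}, arXiv:2610.05972.
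\bibitem{CTV} K. Costello, T. Tao, V. Vu, \emph{Random symmetric matrices are almost surely nonsingular}, Duke Math. J. 135 (2006).
\bibitem{Dob} E. Dobrowolski, \emph{On a question of Lehmer and the number of irreducible factors of a polynomial}, Acta Arith. 34 (1979).
\bibitem{Eke} T. Ekedahl, \emph{An infinite version of the Chinese remainder theorem}, Comment. Math. Univ. St. Paul. 40 (1991).
\bibitem{Ers} M. Ershov, \emph{Golod--Shafarevich groups: a survey}, Internat. J. Algebra Comput. 22 (2012).
\bibitem{GiSo} H. Gillet, C. Soul\'e, \emph{An arithmetic Riemann--Roch theorem}, Invent. Math. 110 (1992).
\bibitem{GoSh} E. Golod, I. Shafarevich, \emph{On the class field tower}, Izv. Akad. Nauk SSSR Ser. Mat. 28 (1964).
\bibitem{SGA} A. Grothendieck, \emph{Rev\^etements \'etales et groupe fondamental (SGA 1)}, Lecture Notes in Math. 224, Springer, 1971.
\bibitem{HMR} F. Hajir, C. Maire, R. Ramakrishna, \emph{Cutting towers of number fields}, Ann. Math. Qu\'ebec 45 (2021).
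\bibitem{Ked} K. Kedlaya, \emph{A construction of polynomials with squarefree discriminants}, Proc. Amer. Math. Soc. 140 (2012).
\bibitem{KP} T. Keller, C. Pagano, \emph{Golod--Shafarevich for arithmetic surfaces}, arXiv:2610.06461.
\bibitem{Koe} J. K\"onig, \emph{On number fields with $k$-free discriminant}, arXiv preprint, 2018.
\bibitem{Kon} S. Konyagin, \emph{Estimates for Gaussian sums and Waring's problem modulo a prime}, Trudy Mat. Inst. Steklov. 198 (1992).
\bibitem{Lip} J. Lipman, \emph{Desingularization of two-dimensional schemes}, Ann. of Math. 107 (1978).
\bibitem{Osa} H. Osada, \emph{The Galois groups of the polynomials $X^n+aX^l+b$}, J. Number Theory 25 (1987).
\bibitem{Poo} B. Poonen, \emph{Bertini theorems over finite fields}, Ann. of Math. 160 (2004).
\bibitem{Sid} Z. \v Sid\'ak, \emph{Rectangular confidence regions for the means of multivariate normal distributions}, J. Amer. Statist. Assoc. 62 (1967).
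\bibitem{Ste} B. Steklov, \emph{Galois coinvariants and fundamental groups of arithmetic schemes}, arXiv:2610.16760.
\bibitem{Uchida} K. Uchida, \emph{Unramified extensions of quadratic number fields II}, T\^ohoku Math. J. 22 (1970).
\bibitem{Yamamoto} Y. Yamamoto, \emph{On unramified Galois extensions of quadratic number fields}, Osaka J. Math. 7 (1970).
\end{thebibliography}
\end{document}
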